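\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\dif}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal Hamiltonians for Brownian noise]{The optimal class of Hamiltonians for Hamilton--Jacobi equations with Brownian noise}
\author{Claude}
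\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how irregular the Hamiltonian in $\dif u=H(\nabla u)\circ\dif W$ can be when $W$ is a Brownian motion. In every dimension the Wong--Zakai approximations are tight for all Lipschitz data if and only if, on every ball, $|H(p)-H(q)|^2\le (V(p)-V(q))\cdot(p-q)$ for a bounded vector field $V$. They converge, uniformly with respect to a drift added to the path, if and only if $H$ is a limit of smooth functions in the associated seminorms. In particular $H\in C^1$ is sufficient, no H\"older exponent below one is sufficient, and in one dimension the exact condition is $H\in W^{1,2}_{\mathrm{loc}}$. In dimension three we construct a Lipschitz Hamiltonian for which the approximations have no limit in law. The proof rests on an integral estimate in which the It\^o--Stratonovich correction is dominated by a divergence.
\end{abstract}

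\maketitle

\section{Introduction}

\noindent Hamilton--Jacobi equations with multiplicative white noise describe fronts whose speed fluctuates rapidly in time. They also arise in pathwise stochastic control, see \cite{LS2} and the lecture notes \cite{Sou}. The spatially homogeneous model is
\begin{equation}\label{eq:main}
\begin{split}
\dif u&=F(\nabla u,\D^2u)\,\dif t+H(\nabla u)\circ\dif W,\\
u(0)&=u_0,\qquad t\in(0,T),\ x\in\R^N,
\end{split}
\end{equation}
where $F$ is degenerate elliptic, possibly zero, $H=(H_1,\dots,H_m)$ is continuous and $W$ is an $m$-dimensional Wiener process.

The basic obstacle is that $\nabla u$ develops jumps. From then on the evolution is irreversible, and information is lost whenever the driving path changes direction. For a Brownian path infinitely many such losses have to be summed. Lions and Souganidis \cite{LS1,LS2} constructed solutions as limits of viscosity solutions driven by regularized paths. For $F=0$ they proved that this is possible for \emph{all continuous} paths and all data exactly when $H$ is a difference of convex functions, see \cite{LS2,Sou}. The results on regularization by noise in \cite{GG} and on the speed of propagation in \cite{GGLS} concern Hamiltonians of this class.

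For Brownian paths less is needed. The question of how much less is discussed in \cite{Sou} and studied in depth by Lions, Seeger and Souganidis \cite{LSS}. They obtain well-posedness for $H$ in the real interpolation space with parameters $(\frac12,1)$ between differences of convex functions and continuous functions. This space contains $C^{1,\delta}$ for every $\delta>0$. In the other direction, the example $H(p)=|p|^\beta$ shows that H\"older exponents $\beta<\frac12$ do not suffice. To our knowledge these are the best available results. They leave undecided the classes $C^1$, $C^{0,1}$ and $C^{0,\beta}$ with $\frac12\le\beta<1$, and they give no Brownian counterpart of the characterization by differences of convex functions.

In this paper we prove such a characterization. The idea comes from the work of Hofmanov\'a, R\"oger and von Renesse \cite{HRR} on stochastic mean curvature flow of graphs, continued in \cite{DHR}. These authors work with the It\^o form of the equation and with integral quantities. They find that the second order terms which the noise creates in the area balance add up to a divergence, and so vanish upon integration. For $F=0$ the It\^o form of \eqref{eq:main} is formally
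\begin{equation}\label{eq:ito}
\dif u=\frac12\sum_{i=1}^m \nabla H_i(\nabla u)\otimes\nabla H_i(\nabla u):\D^2u\,\dif t+H(\nabla u)\cdot\dif W.
\end{equation}
For $N\ge2$ the correction in \eqref{eq:ito} is in general not a divergence. Suppose, however, that $\sum_i\nabla H_i\otimes\nabla H_i\le\frac12(\D V+\D V^T)$ for a vector field $V$, or in integrated form
\begin{equation}\label{eq:dom}
|H(p)-H(q)|^2\le\big(V(p)-V(q)\big)\cdot(p-q).
\end{equation}
Then for \emph{convex} $u$ the correction is at most $\frac12\diver V(\nabla u)$, and one integration by parts gives an estimate that contains no derivative of $H$. Convex solutions are all one needs, because the doubling argument of Lions and Souganidis controls the difference of any two solutions by a convex one. We show that this argument loses nothing: condition \eqref{eq:dom} is also necessary.

Inequality \eqref{eq:dom} is familiar from a different context. It is the monotonicity condition of the variational theory \cite{KR} for the It\^o equation $\dif v=\frac12\diver V(\nabla v)\,\dif t+H(\nabla v)\cdot\dif W$. When $V$ is a gradient it is also a real analogue of the condition that defines the complex Sobolev space of Dinh and Sibony \cite{DS}.

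\section{Mathematical framework and main results}

Throughout, $H\in C(\R^N;\R^m)$, the function $F$ is continuous and nondecreasing in its matrix argument, and all paths start at the origin. For a piecewise linear path $z:[0,T]\to\R^m$ let $S(z)$ be the viscosity solution of
\begin{equation}\label{eq:reg}
\partial_tu=F(\nabla u,\D^2u)+H(\nabla u)\cdot\dot z,\qquad u(0)=u_0.
\end{equation}
We take either $u_0\in BUC(\R^N)$, or $F=0$ and $u_0$ Lipschitz. In both cases \eqref{eq:reg} has a unique uniformly continuous solution and the comparison principle holds \cite{CIL,GGIS}. In particular, the evolution is a contraction in the supremum norm and preserves Lipschitz constants.

For a deterministic partition $\Pi$ of $[0,T]$ with mesh $|\Pi|$, let $W^\Pi$ be the piecewise linear interpolation of $W$. The functions $u^\Pi=S(W^\Pi)$ are the Wong--Zakai approximations of \eqref{eq:main}.

\begin{defin}\label{def:wp}
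Problem \eqref{eq:main} is \emph{well posed} if
$$\sup_b\big\|S(W^\Pi+b)-S(W^{\Pi'}+b)\big\|_{L^\infty([0,T]\times\R^N)}\to0\quad\text{in probability}$$
as $|\Pi|,|\Pi'|\to0$, where the supremum is over all piecewise linear paths $b$. The limit of $u^\Pi$ is then called the solution of \eqref{eq:main}.
\end{defin}

The uniformity in the drift $b$ expresses the pathwise character of the theory. It follows from any estimate that involves only the difference of the two paths, such as the estimate of \cite{LS2} for differences of convex functions.

Let $B_R$ be the closed ball of radius $R$ about the origin and $|K|_R=\sup_{B_R}|K|$. When two points $p,q$ are understood, we write $[K]=K(p)-K(q)$.

\begin{defin}\label{def:class}
A map $V:B_R\to\R^N$ \emph{dominates} $K:B_R\to\R^m$ if $|[K]|^2\le[V]\cdot(p-q)$ for all $p,q\in B_R$. We set
$$\|K\|_R=|K|_R+\inf\big\{(R\,|V|_R)^{1/2};\ V\text{ dominates }K\big\}.$$
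The class $\cH$ consists of the continuous $H$ with $\|H\|_R<\infty$ for all $R$. The class $\cH_0$ consists of those with $\inf_{G\in C^\infty}\|H-G\|_R=0$ for all $R$.
\end{defin}

If $V_i$ dominates $K_i$, then $(1+\lambda)V_1+(1+\lambda^{-1})V_2$ dominates $K_1+K_2$ for every $\lambda>0$. Hence $\|\cdot\|_R$ is a seminorm. If $K$ has Lipschitz constant $\ell$ on $B_R$, then $V(p)=\ell^2p$ dominates it, so
\begin{equation}\label{eq:lip}
\|K\|_R\le|K|_R+R\ell.
\end{equation}
Thus $\cH_0\subset\cH$. Membership in either class can be checked componentwise.

Our first result says that $\cH$ separates compactness from instantaneous blow-up.

\begin{thm}\label{thm:dich}
Let $F=0$.
\begin{enumerate}
\item If $H\in\cH$ and $u_0$ is Lipschitz, the laws of $u^\Pi$ are tight for the topology of locally uniform convergence on $[0,T]\times\R^N$. If $u_0$ is also convex or concave, then $u^\Pi$ converges locally uniformly in probability as $|\Pi|\to0$.
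\item If $H\notin\cH$, there is $R>0$ such that the following holds almost surely for all $t>0$. For $u_0=R|x|$ we have $u^\Pi(t,\cdot)\to+\infty$ as $|\Pi|\to0$. For the bounded datum $u_0=\min(2R|x|,1)$ we have
$$\liminf_{|\Pi|\to0}\ \sup_{[0,t]\times B_{1/(2R)}}|u^\Pi-u_0|\ge\tfrac14 .$$
In particular, for these data no sequence of approximations with $|\Pi|\to0$ is tight.
\end{enumerate}
\end{thm}

The second result characterizes well-posedness.

\begin{thm}\label{thm:wp}
The following are equivalent.
\begin{enumerate}
\item $H\in\cH_0$.
\item Problem \eqref{eq:main} is well posed for every $F$ and every $u_0\in BUC(\R^N)$.
\item Problem \eqref{eq:main} is well posed for $F=0$ and every bounded Lipschitz $u_0$.
\end{enumerate}
Moreover, let $u,\tilde u$ be the solutions for $H,\tilde H\in\cH_0$, with the same $F$ and the same bounded $R$-Lipschitz datum. Then for every $r\ge2$
\begin{equation}\label{eq:stab}
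\big(\E\|u-\tilde u\|_{L^\infty}^r\big)^{1/r}\le C(N,m,r)\,\sqrt T\,\|H-\tilde H\|_R.
\end{equation}
\end{thm}

In terms of classical function spaces this gives the following picture.

\begin{cor}\label{cor:classes}
\begin{enumerate}
\item $\cH_0$ contains all $C^1$ functions, all differences of convex functions, and all $g\circ\psi$ with $\psi$ convex and $g\in W^{1,2}_{\mathrm{loc}}(\R)$.
\item If $N=1$, then $\cH=\cH_0=W^{1,2}_{\mathrm{loc}}$. Hence, for $F=0$, the approximations $u^\Pi$ converge locally uniformly in probability for all $u_0\in BUC(\R)$ if and only if $H\in W^{1,2}_{\mathrm{loc}}$.
\item The function $|p|^\beta$ belongs to $\cH_0$ for $\beta>\frac12$, and does not belong to $\cH$ for $0<\beta\le\frac12$. There is $H\in\bigcap_{\beta<1}C^{0,\beta}$ that does not belong to $\cH$.
\item Locally Lipschitz functions belong to $\cH$. For $N\ge2$ some Lipschitz functions do not belong to $\cH_0$.
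\end{enumerate}
\end{cor}

The failure for Lipschitz Hamiltonians is not an artifact of Definition \ref{def:wp}.

\begin{thm}\label{thm:lip}
Let $N=3$, $m=1$, $F=0$. There are a bounded Lipschitz $H$, a datum $u_0\in C_c^\infty(\R^3)$ and $t_0\in(0,T]$ such that $u^\Pi(t_0,0)$ does not converge in law along the dyadic partitions.
\end{thm}

The proofs are organized as follows. In Section \ref{sec:reg} we reduce \eqref{eq:reg} to an iteration of convex envelopes and introduce a functional that measures the information lost along a path. The doubling of variables and the use of Hopf's formula there are taken from \cite{LS2,Sou,LSS}. Section \ref{sec:wz} contains the main estimate. We cannot use \eqref{eq:ito} itself, since neither $H$ nor $u$ is smooth. We replace the supremum in Hopf's formula by a Laplace integral. The It\^o--Stratonovich correction then becomes a variance and $\diver V(\nabla u)$ becomes a covariance. The two are compared by symmetrization, as in the Young measure argument of \cite{HRR}. In Section \ref{sec:nec} we construct a dominating field from the losses of the solution and obtain both necessity statements. Section \ref{sec:ex} contains the proofs of Corollary \ref{cor:classes} and Theorem \ref{thm:lip}.

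\begin{rem}
For $N\ge2$ and $H\in\cH\setminus\cH_0$, the sequence $u^\Pi$ converges for some data by Theorem \ref{thm:dich} and, at least for $N\ge3$, it may diverge for others. We do not classify the individual data. In particular, we do not know whether Theorem \ref{thm:lip} holds for $N=2$.
\end{rem}

\section{Regularized paths}\label{sec:reg}

This section is deterministic. Fix $R>0$ and let $\Xi=(\Xi_0,\dots,\Xi_n)$ be continuous functions on $B_R$ with $\Xi_0=0$. Call a sequence of functions $0=A_0\le A_1\le\dots\le A_n$ \emph{admissible} if every $\Xi_k+A_k$ is concave and upper semicontinuous. Let $f^*$ denote the Legendre transform, with $f=+\infty$ outside its domain, and define
\begin{equation}\label{eq:iter}
U_0=0,\qquad U_{k+1}=\big(U_k-\Xi_{k+1}+\Xi_k\big)^{**},\qquad A_k=-U_k-\Xi_k\quad\text{on }B_R.
\end{equation}
By induction, $(A_k)$ is the pointwise smallest admissible sequence. We call
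$$L_R(\Xi)=\sup_{B_R}A_n$$
the \emph{loss} of $\Xi$. For a path $t\mapsto\Xi(t)\in C(B_R)$, the loss is the supremum of the losses of all finite subsequences $\Xi(0),\Xi(t_1),\dots,\Xi(t_n)$ with $t_1\le\dots\le t_n$.

\begin{lemma}\label{lem:loss}
\begin{enumerate}
\item $L_R$ is subadditive and positively homogeneous.
\item Deleting terms does not increase $L_R$. Inserting, in their natural order, points of the segment between two consecutive terms does not change it.
\item $0\le A_{k+1}-A_k\le2|\Xi_{k+1}-\Xi_k|_R$.
\item If $\D^2\Xi_k\le c\,\mathrm{Id}$ for all $k$ and some $c\ge0$, then $L_R(\Xi)\le cR^2/2$.
\item $z\mapsto L_R(H\cdot z)$ is lower semicontinuous under pointwise convergence of paths.
\end{enumerate}
\end{lemma}

\begin{proof}
Sums, positive multiples, subsequences and linear interpolations of admissible sequences are admissible. This gives (i) and (ii). For (iii), the function $A_k+\Xi_k-\Xi_{k+1}+|\Xi_{k+1}-\Xi_k|_R$ is a competitor for $A_{k+1}$. For (iv), use the competitor $\frac c2(R^2-|p|^2)$. By (i) and (iii), $L_R$ is continuous on sequences of a fixed length, and (v) follows.
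\end{proof}

By Hopf's formula \cite{BE,LR}, the solution of $\partial_tu=P(\nabla u)$ with continuous $P$ and convex Lipschitz datum $f$ is $(f^*-tP)^*$. If $P$ is bounded and Lipschitz, this extends to all finite convex $f$ by monotone approximation and finite speed of propagation.

Let $\Xi$ be a piecewise linear path in $C(\R^N)$ and let $\Phi$ solve
\begin{equation}\label{eq:cone}
\partial_t\Phi=\dot\Xi(t,\nabla\Phi),\qquad\Phi(0,x)=R|x|.
\end{equation}
At the nodes we have $\Phi(t_k)=U_k^*$, so $\Phi(t_k,0)=\sup_{B_R}(\Xi_k+A_k)$. Any time can be declared a node, and therefore
\begin{equation}\label{eq:hopf}
\big|\Phi(t,0)-L_R(\Xi|_{[0,t]})\big|\le|\Xi(t)|_R.
\end{equation}
The next two lemmas compare the loss with general solutions. We use the seminorm
$$M_R(\Xi)=L_R(\Xi)+L_R(-\Xi)+\sup_t|\Xi(t)|_R.$$

\begin{lemma}\label{lem:doubling}
Let $\Xi^1,\Xi^2$ be piecewise linear paths in $C(\R^N)$. Let $u^i$ solve $\partial_tu^i=F(\nabla u^i,\D^2u^i)+\dot\Xi^i(t,\nabla u^i)$ with a common $R$-Lipschitz datum, which is bounded unless $F=0$. Then $\|u^1-u^2\|_{L^\infty}\le M_R(\Xi^1-\Xi^2)$.
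\end{lemma}

\begin{proof}
Put $\Xi=\Xi^1-\Xi^2$ and $w(t,\xi)=\sup_y\big(u^1(t,y+\xi)-u^2(t,y)\big)$. This function is uniformly continuous and $w(0,\xi)\le R|\xi|$. We check that it is a subsolution of \eqref{eq:cone} between consecutive nodes.

Let $w-\varphi$ have a strict local maximum at $(\bar t,\bar\xi)$, with $\varphi$ smooth. For $\beta>0$, maximize
$$u^1(t,x)-u^2(t,y)-\varphi(t,x-y)-\beta\sqrt{1+|y|^2}$$
over $y\in\R^N$ and $(t,x-y)$ near $(\bar t,\bar\xi)$. At the maximum points $(t,x-y)\to(\bar t,\bar\xi)$ as $\beta\to0$. By \cite[Theorem 8.3]{CIL} there are matrices $X\le Y+O(\beta)$, bounded uniformly in $\beta$, and $q=\nabla\varphi+O(\beta)$ with
$$\partial_t\varphi\le F(\nabla\varphi,X)-F(q,Y)+\dot\Xi^1(t,\nabla\varphi)-\dot\Xi^2(t,q).$$
Letting $\beta\to0$ and using the ellipticity of $F$ gives $\partial_t\varphi\le\dot\Xi(\bar t,\nabla\varphi)$.

Hence $u^1(t,x)-u^2(t,x)\le w(t,0)\le\Phi(t,0)$. Apply \eqref{eq:hopf} and exchange the indices.
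\end{proof}

\begin{lemma}\label{lem:local}
Let $u$ solve $\partial_tu=\dot\Xi(t,\nabla u)$ with $u_0=\min(2R|x|,1)$. If $|u-u_0|\le\eta<\frac14$ on $[0,t]\times B_{1/(2R)}$, then $L_R(\Xi|_{[0,t]})\le\eta+|\Xi(t)|_R$.
\end{lemma}

\begin{proof}
The solution $\Phi$ of \eqref{eq:cone} is $R$-Lipschitz in $x$, and $\Phi(0)\le u_0$ on $B_{1/(2R)}$. As long as $\Phi(s,0)\le\frac14$ and $s\le t$, we have $\Phi\le\frac34\le u$ on the boundary of this ball. Comparison in the ball then gives $\Phi(s,0)\le u(s,0)\le\eta<\frac14$. By continuity this persists up to time $t$, and \eqref{eq:hopf} applies.
\end{proof}

Finally, let $F=0$ and let $u_0$ be convex. Assume that $u_0$ is Lipschitz, or that $H$ is bounded and Lipschitz. Put $\cT_sf=(f^*-s\cdot H)^*$ for $s\in\R^m$. Given a continuous path $z$ and a partition $\Sigma$ of $[0,t]$, let $u_\Sigma$ be the result of applying to $u_0$ the operators $\cT_s$, with $s$ running through the increments of $z$ along $\Sigma$.

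\begin{lemma}\label{lem:convex}
For every $\Sigma$ we have $S(z^\Pi)(t)\ge u_\Sigma-o(1)$ uniformly in $x$ as $|\Pi|\to0$. Moreover, $S(z^\Pi)(t)\to\sup_\Sigma u_\Sigma$ pointwise.
\end{lemma}

\begin{proof}
Let $c$ bound $|H|$ on the domain of $u_0^*$, and let $\omega$ be the modulus of continuity of $z$. The operators $\cT_s$ preserve order, commute with constants, and satisfy $|\cT_sf-\cT_{s'}f|\le c|s-s'|$. Also $\cT_s\cT_{s'}f\ge\cT_{s+s'}f$, because $(\cT_{s'}f)^*\le f^*-s'\cdot H$. So $u_\Sigma$ increases under refinement.

Let $\Pi_t=(\Pi\cap[0,t])\cup\{t\}$. Then $|S(z^\Pi)(t)-u_{\Pi_t}|\le c\,\omega(|\Pi|)$. If $\Sigma$ has $n$ cells, move each of its nodes to the nearest node of $\Pi_t$ and then refine. This gives $u_{\Pi_t}\ge u_\Sigma-2nc\,\omega(|\Pi|)$, and both claims follow.
\end{proof}

\section{Wong--Zakai limit}\label{sec:wz}

\subsection{Estimates}

We begin with the rigorous form of the bound on the It\^o--Stratonovich correction. Let $\varrho$ be the centered Gaussian density on $\R^N$ with covariance $a^2\,\mathrm{Id}$. Then $\int|x|\varrho\,\dif x\le a\sqrt N$ and $\int|\nabla\varrho|\,\dif x\le\sqrt N/a$.

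\begin{lemma}\label{lem:key}
Let $K\in C(B_R;\R^m)$ be dominated by a bounded field $V$, and let $U$ be bounded and convex on $B_R$. Then
$$E(s)=\int_{\R^N}(U-s\cdot K)^*(x)\,\varrho(x)\,\dif x,\qquad s\in\R^m,$$
is differentiable, $|\nabla E|\le|K|_R$, and
\begin{equation}\label{eq:key}
E(s)\le E(0)+\nabla E(0)\cdot s+\frac{\sqrt N\,|V|_R}{2a}\,|s|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The field $V$ is monotone. It is therefore continuous almost everywhere \cite{AA}, hence Lebesgue measurable. For $\alpha>0$ define
$$\Phi_\alpha(s,x)=\frac1\alpha\log\bigg(\frac1{|B_R|}\int_{B_R}e^{\alpha(p\cdot x-U(p)+s\cdot K(p))}\,\dif p\bigg).$$
Let $\mu=\mu_{s,x}$ be the probability measure on $B_R$ whose density is proportional to the integrand. Then $\nabla_s\Phi_\alpha=\int K\,\dif\mu$, and $\D_s^2\Phi_\alpha$ is $\alpha$ times the covariance matrix of $K$ under $\mu$. In particular $\D_s^2\Phi_\alpha\ge0$. Writing covariances as double integrals, we find
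\begin{align*}
\operatorname{tr}\D_s^2\Phi_\alpha&=\frac\alpha2\iint|K(p)-K(q)|^2\,\dif\mu(p)\,\dif\mu(q)\\
&\le\frac\alpha2\iint\big(V(p)-V(q)\big)\cdot(p-q)\,\dif\mu(p)\,\dif\mu(q)\\
&=\alpha\Big(\int V\cdot p\,\dif\mu-\int V\,\dif\mu\cdot\int p\,\dif\mu\Big)=\diver_x\int V\,\dif\mu_{s,x}.
\end{align*}
Multiply by $\varrho$ and integrate by parts. The function $E_\alpha(s)=\int\Phi_\alpha\varrho\,\dif x$ thus satisfies
$$|\nabla E_\alpha|\le|K|_R,\qquad 0\le\D^2E_\alpha\le a^{-1}\sqrt N\,|V|_R\,\mathrm{Id}.$$

The function $U$ is continuous in the interior of $B_R$, and $\limsup_{\lambda\uparrow1}U(\lambda p)\le U(p)$ by convexity. So the essential supremum of the exponent equals its supremum, and $\Phi_\alpha\to(U-s\cdot K)^*$ as $\alpha\to\infty$. By dominated convergence $E_\alpha\to E$. The uniform bounds on $\nabla E_\alpha$ and $\D^2E_\alpha$ pass to the limit and give the claim.
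\end{proof}

\begin{prop}\label{prop:est}
For $K\in C(\R^N;\R^m)$, $r\ge2$ and every partition $\Pi$,
$$\big(\E\,M_R(K\cdot W^\Pi)^r\big)^{1/r}\le C(N,m,r)\,\sqrt T\,\|K\|_R.$$
\end{prop}

\begin{proof}
Let $V\ne0$ be a bounded field dominating $K$ on $B_R$. Let $\Phi$ solve \eqref{eq:cone} with $\Xi=K\cdot W^\Pi$, and put $\Delta_kW=W(t_{k+1})-W(t_k)$. Since $\Phi(t_{k+1})=(U_k-\Delta_kW\cdot K)^*$, we can apply \eqref{eq:key} in each step. By Jensen's inequality and summation,
$$\Phi(T,0)\le\int\Phi(T)\varrho\,\dif x\le Ra\sqrt N+\sum_kg_k\cdot\Delta_kW+\frac{\sqrt N\,|V|_R}{2a}\sum_k|\Delta_kW|^2 .$$
Here $|g_k|\le|K|_R$, and $g_k$ is a Borel function of the earlier increments. By the Burkholder--Davis--Gundy inequality the first sum has $L^r(\Omega)$-norm at most $C\sqrt T|K|_R$. By Minkowski's inequality the second has norm at most $CT$. Choose $a=(T|V|_R/R)^{1/2}$ and take the infimum over $V$. In view of \eqref{eq:hopf}, this bounds $L_R(K\cdot W^\Pi)$. The same argument applies to $-K$, and the last term of $M_R$ is at most $|K|_R\sup_t|W(t)|$.
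\end{proof}

\subsection{Compactness}

\begin{proof}[Proof of Theorem \ref{thm:dich}\,(i)]
Let $u_0$ be $R$-Lipschitz. If $s<t$ are nodes of $\Pi$, apply Lemma \ref{lem:doubling} on $[s,t]$ with datum $u^\Pi(s)$ and $\Xi^2=0$. Proposition \ref{prop:est} gives
$$\big(\E\|u^\Pi(t)-u^\Pi(s)\|_{L^\infty}^r\big)^{1/r}\le C\|H\|_R\,|t-s|^{1/2}.$$
If $s,t$ lie in one cell, the same bound follows from $\|u^\Pi(t)-u^\Pi(s)\|_{L^\infty}\le|H|_R|W^\Pi(t)-W^\Pi(s)|$. Hence it holds for all $s,t$. By Kolmogorov's criterion,
\begin{equation}\label{eq:modulus}
\E\sup_{s<t}\frac{\|u^\Pi(t)-u^\Pi(s)\|_{L^\infty}}{|t-s|^{1/4}}\le C(N,m,T)\,\|H\|_R .
\end{equation}
As $u^\Pi(t)$ is $R$-Lipschitz, the Arzel\`a--Ascoli theorem yields tightness.

If $u_0$ is convex, $u^\Pi(t,x)$ converges by Lemma \ref{lem:convex}. The limit is almost surely finite by \eqref{eq:modulus} and Fatou's lemma. Together with \eqref{eq:modulus} and the Lipschitz bound this gives locally uniform convergence in probability. For concave data, replace $u$ by $-u$ and $H$ by $-H(-\,\cdot)$.
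\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm:wp}, (i)$\Rightarrow$(ii) and \eqref{eq:stab}]
By the contraction property we may assume that $u_0$ is bounded and $R$-Lipschitz. Let $G$ be smooth and $K=H-G$. Lemma \ref{lem:doubling} and Lemma \ref{lem:loss}\,(i),(iv) give
\begin{multline*}
\sup_b\|S(W^\Pi+b)-S(W^{\Pi'}+b)\|_{L^\infty}\le M_R\big(H\cdot(W^\Pi-W^{\Pi'})\big)\\
\le M_R(K\cdot W^\Pi)+M_R(K\cdot W^{\Pi'})+C(G,R)\,\|W^\Pi-W^{\Pi'}\|_{L^\infty}.
\end{multline*}
Take expectations and let $|\Pi|,|\Pi'|\to0$. By Proposition \ref{prop:est} the upper limit is at most $C\sqrt T\|H-G\|_R$, which is arbitrarily small. This proves (ii). Lemma \ref{lem:doubling} and Proposition \ref{prop:est} with $K=H-\tilde H$ give \eqref{eq:stab} for the approximations, and Fatou's lemma gives it for the limits.
\end{proof}

\section{Necessary conditions}\label{sec:nec}

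\subsection{Two-point inequalities}

Let $g$ be convex on $B_R$ with $|g|_R\le\Lambda$. For $p\in B_{R/2}$ we denote by $\partial g(p)$ the subgradient of least norm. It satisfies $|\partial g(p)|\le4\Lambda/R$.

\begin{lemma}\label{lem:product}
\begin{enumerate}
\item For $g$ as above and every function $a\ge0$,
$$[g]\,[a]\le[a\,\partial g]\cdot(p-q),\qquad p,q\in B_{R/2}.$$
\item Let $G=G_+-G_-$ with $G_\pm$ convex and $|G_\pm|_R\le\Lambda$, and let $K$ be real and bounded. Then $[G][K]\le[V]\cdot(p-q)$ on $B_{R/2}$ for a field with $|V|\le8\Lambda|K|_R/R$.
\item Every such $G$ is a limit of smooth functions in $\|\cdot\|_{R/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By convexity, $\partial g(q)\cdot(p-q)\le[g]\le\partial g(p)\cdot(p-q)$. Multiplying the first inequality by $a(q)$ and the second by $a(p)$ gives (i). For (ii), apply (i) to both terms of
$$[G][K]=[G_+]\big[|K|_R+K\big]+[G_-]\big[|K|_R-K\big].$$
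For (iii), let $G^\nu$ be a mollification of $G$. On $B_{R/2}$ the function $G-G^\nu$ tends to zero uniformly and is a difference of convex functions bounded by $2\Lambda$. Apply (ii) on this ball with both factors equal to $G-G^\nu$.
\end{proof}

The next lemma turns the losses into a vector field.

\begin{lemma}\label{lem:field}
Let $m=1$. Let $Z_0=0,Z_1,\dots,Z_\kappa$ be a random sequence with increments $\Delta_kZ=Z_{k+1}-Z_k=\pm\gamma$ and $0<\E\kappa<\infty$. Define $U_k,A_k$ by \eqref{eq:iter} with $\Xi_k=HZ_k$, and assume $|U_k|_R,|A_k|_R\le\Lambda$ for $k\le\kappa$, with a constant $\Lambda$. Put
$$Q=\gamma^2\,\E\kappa,\qquad G=\frac2Q\,\E\sum_{k<\kappa}U_k\,\Delta_kZ .$$
Then there is a field $V$ on $B_{R/2}$ with $|V|\le16\Lambda^2/(QR)$ and
\begin{equation}\label{eq:field}
[H]\,[H-G]\le[V]\cdot(p-q)+\frac{4\gamma\Lambda|H|_R}{Q},\qquad p,q\in B_{R/2}.
\end{equation}
\end{lemma}

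\begin{proof}
Let $a_k=A_{k+1}-A_k\ge0$. Then $[U_k]-[H]\Delta_kZ=[U_{k+1}]+[a_k]$. Squaring and summing gives
$$\gamma^2\kappa\,[H]^2-2[H]\sum_{k<\kappa}[U_k]\Delta_kZ=[U_\kappa]^2+2\sum_{k<\kappa}[U_{k+1}][a_k]+\sum_{k<\kappa}[a_k]^2 .$$
The left-hand side has expectation $Q[H][H-G]$. On the right, $[U_\kappa]^2\le16\Lambda^2R^{-2}|p-q|^2$. The second term is estimated by Lemma \ref{lem:product}\,(i). By Lemma \ref{lem:loss}\,(iii), the third is at most
$$2\gamma|H|_R\big(A_\kappa(p)+A_\kappa(q)\big)\le4\gamma\Lambda|H|_R.$$
So \eqref{eq:field} holds with
$$V(p)=\frac1Q\Big(\frac{16\Lambda^2}{R^2}\,p+2\,\E\sum_{k<\kappa}a_k(p)\,\partial U_{k+1}(p)\Big).$$
Each of the two terms in parentheses is bounded by $8\Lambda^2/R$. Measurability is clear, since the sequence $Z$ takes only countably many values.
\end{proof}

We apply this lemma to random walks embedded in a real Wiener process. Let
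$$\sigma_0=0,\qquad\sigma_{k+1}=\inf\{t>\sigma_k;\ |W(t)-W(\sigma_k)|=\gamma\}.$$
We call these the \emph{$\gamma$-times} of $W$. For a stopping time $\kappa$ of the walk $(W(\sigma_k))$, Wald's identity reads $\E\sigma_\kappa=\gamma^2\E\kappa$.

\subsection{Blow-up}

\begin{proof}[Proof of Theorem \ref{thm:dich}\,(ii)]
Let $\Omega_R$ be the event that $L_R(H\cdot W|_{[0,t]})<\infty$ for some $t>0$. By Blumenthal's law its probability is zero or one. If $\Prob(\Omega_R)=0$ for some $R$, then Lemma \ref{lem:loss}\,(v) shows that almost surely $L_R(H\cdot W^\Pi|_{[0,t]})\to\infty$ for all $t>0$. The assertions then follow from \eqref{eq:hopf} and Lemma \ref{lem:local}. It therefore suffices to show that $\Prob(\Omega_R)=1$ implies $\|H\|_{R/2}<\infty$.

Let $\tilde W$ be obtained from $W$ by changing the sign of all components but the $i$-th. It is again a Wiener process, and
\begin{equation}\label{eq:flip}
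2H_iW_i=H\cdot W+H\cdot\tilde W .
\end{equation}
By Lemma \ref{lem:loss}\,(i) we may thus assume $m=1$. Choose $t,\lambda>0$ such that, with probability at least $\frac12$,
$$L_R(HW|_{[0,t]})\le\lambda\quad\text{and}\quad\sup_{[0,t]}|W|\le\lambda.$$

For $\gamma\le1$ let $Z_k=W(\sigma_k)$, and let $\kappa$ be the first index with $|A_k|_R>\lambda$ or $|Z_k|>\lambda$. Then $\E\kappa<\infty$. By Lemma \ref{lem:loss}\,(iii), the hypothesis of Lemma \ref{lem:field} holds with $\Lambda$ independent of $\gamma$. On the above event $\sigma_\kappa>t$, so $Q=\E\sigma_\kappa\ge t/2$. By optional stopping, $G=0$. Hence
$$[H]^2\le[V_\gamma]\cdot(p-q)+C\gamma\quad\text{on }B_{R/2},$$
with $V_\gamma$ bounded uniformly in $\gamma$. By Tychonoff's theorem, $(V_\gamma)$ has a cluster point for pointwise convergence as $\gamma\to0$. This cluster point is bounded and dominates $H$ on $B_{R/2}$.
\end{proof}

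\subsection{Approximation by smooth Hamiltonians}

The implication (ii)$\Rightarrow$(iii) of Theorem \ref{thm:wp} is trivial. For the remaining one we use a walk that is confined to a short interval. The steps that confine it produce a difference of convex functions close to $H$.

\begin{proof}[Proof of Theorem \ref{thm:wp}, (iii)$\Rightarrow$(i)]
Fix $R>0$ and $\eta\in(0,1)$.

\emph{Step 1: Small losses.} In Definition \ref{def:wp} take $u_0=\min(2R|x|,1)$ and $b=-W^\Pi$, so that $S(W^\Pi+b)=u_0$. Lemma \ref{lem:local} shows that $L_R(H\cdot(W^{\Pi'}-W^\Pi))\to0$ in probability as $|\Pi|,|\Pi'|\to0$. Let one of the two meshes tend to zero first. By Lemma \ref{lem:loss}\,(v) and Fatou's lemma, $L_R(\pm H\cdot(W-W^\Pi))\to0$ in probability. As in \eqref{eq:flip} we may assume $m=1$. Fix $\Pi$ such that, with probability at least $\frac34$,
\begin{equation}\label{eq:small}
L_R\big(H(W-W^\Pi)\big)+L_R\big(H(W^\Pi-W)\big)\le\eta/2 .
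\end{equation}

\emph{Step 2: The confined walk.} Let $\eps\in(0,1)$, $l\in\mathbb N$, $\gamma=\eps/l$ and $n=\lfloor T/(2\eps^2)\rfloor$. Let $\rho_j$ be the $\eps$-times of $W$. They occur among the $\gamma$-times $\sigma_k$. We define a sequence $Z$ consisting of $n$ cycles. In the $j$-th cycle, $Z$ first runs through the values
$$W(\sigma_k)-W(\rho_{j-1}),\qquad\rho_{j-1}<\sigma_k\le\rho_j .$$
We call these steps \emph{free}. Then $Z$ moves from $\pm\eps$ back to $0$ in $l$ \emph{return} steps of size $\gamma$. Thus $|Z_k|\le\eps$ and $|\Delta_kZ|=\gamma$.

By Lemma \ref{lem:loss}\,(ii), merging the return steps of each cycle into one step does not change $L_R(HZ)$. The merged sequence has the form $W(s_i)-W(r_i)$, with nondecreasing sequences $s_i,r_i\le\rho_n$ and
$$0\le s_i-r_i\le d_\eps:=\max_{j\le n}(\rho_j-\rho_{j-1}).$$
As $\eps\to0$, we have $\rho_n\to T/2$ and $d_\eps\to0$ in probability. On $\{\rho_n\le T\}$ write
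$$W(s_i)-W(r_i)=(W-W^\Pi)(s_i)+(W^\Pi-W)(r_i)+y_i,\qquad y_i=W^\Pi(s_i)-W^\Pi(r_i).$$
The losses of the first two terms are controlled by \eqref{eq:small}. For any smooth $\tilde H$, Lemma \ref{lem:loss}\,(iii),(iv) give
$$L_R(Hy)\le4\,|H-\tilde H|_R\,\|\dot W^\Pi\|_{L^1}+C(\tilde H,R)\,\|\dot W^\Pi\|_{L^\infty}\,d_\eps .$$
Choose first $\tilde H$ close to $H$, and then $\eps$ small with $\eps|H|_R\le\eta$. We obtain, for every $l$,
\begin{equation}\label{eq:good}
\Prob\big(L_R(HZ)\le\eta,\ \rho_n\ge T/4\big)\ge\tfrac12 .
\end{equation}

\emph{Step 3: The decomposition.} Let $\kappa$ be the first index with $|A_k|_R>\eta$, or the last index of $Z$ if there is none. For $k\le\kappa$ we have $|A_k|_R\le3\eta$ and $|U_k|_R\le4\eta$. So Lemma \ref{lem:field} applies with $\Lambda=4\eta$. The number of free steps up to $\kappa$ is a stopping time of the embedded walk. Wald's identity and \eqref{eq:good} therefore give $Q\ge T/8$. In the rest of the proof $C$ depends only on $T$.

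By optional stopping the free steps contribute nothing to $G$. There are at most $nl$ return steps, and every $U_k$ is convex. Sorting the return steps by their sign, we get $G=G_+-G_-$ with $G_\pm$ convex and
\begin{equation}\label{eq:G1}
|G_\pm|_R\le\frac{2}{Q}\,nl\gamma\Lambda\le\frac{C\eta}{\eps}.
\end{equation}
On the other hand, $U_k=-HZ_k-A_k$, and summation by parts yields
$$\sum_{k<\kappa}U_k\Delta_kZ=\frac H2\big(\gamma^2\kappa-Z_\kappa^2\big)-A_\kappa Z_\kappa+\sum_{k<\kappa}(A_{k+1}-A_k)Z_{k+1}.$$
Hence $K=H-G$ satisfies
\begin{equation}\label{eq:G2}
|K|_R\le\frac2Q\Big(\frac12|H|_R\,\eps^2+2\eps\Lambda\Big)\le C\eta\eps .
\end{equation}
Now write $[K]^2=[H][K]+[G][-K]$. Estimate the first term by \eqref{eq:field} and the second by Lemma \ref{lem:product}\,(ii). The factors $\eps$ in \eqref{eq:G1} and \eqref{eq:G2} cancel, and we find
$$[K]^2\le[V]\cdot(p-q)+C\gamma|H|_R\quad\text{on }B_{R/2},\qquad|V|\le C\eta^2/R .$$

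Let $l\to\infty$ and pass to a pointwise cluster point of $(G_+,G_-,V)$. We obtain a difference $G$ of bounded convex functions on $B_R$ with $\|H-G\|_{R/2}\le C\eta$. By Lemma \ref{lem:product}\,(iii), the distance of $H$ from $C^\infty$ in $\|\cdot\|_{R/4}$ is at most $C\eta$. Since $\eta$ and $R$ are arbitrary, $H\in\cH_0$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Classical function spaces}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
By \eqref{eq:lip}, locally Lipschitz functions belong to $\cH$ and $C^1$ functions belong to $\cH_0$. Differences of convex functions are covered by Lemma \ref{lem:product}\,(iii).

Let $\psi$ be convex, let $J\supset\psi(B_{2R})$ be a compact interval, and put $\Gamma(\xi)=\int_{\min J}^\xi|g'|^2$. The Cauchy--Schwarz inequality gives $[g\circ\psi]^2\le[\psi][\Gamma\circ\psi]$. By Lemma \ref{lem:product}\,(i), $\|g\circ\psi\|_R\le C\|g\|_{W^{1,2}(J)}$. A smooth $g$ is a difference of increasing convex functions on $J$, and then $g\circ\psi$ is a difference of convex functions on $B_{2R}$. By density, (i) follows.

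Next, let $V$ dominate $K$, and let $p_0,\dots,p_n$ be consecutive points of a segment $I\subset B_R$ with unit direction $e$. Then
$$\sum_k\frac{|K(p_{k+1})-K(p_k)|^2}{|p_{k+1}-p_k|}\le\big(V(p_n)-V(p_0)\big)\cdot e .$$
So the piecewise linear interpolants of $K$ are bounded in $W^{1,2}(I)$. Therefore $K\in W^{1,2}(I)$ and
\begin{equation}\label{eq:lines}
\int_I|\partial_eK|^2\le2\|K\|_R^2/R .
\end{equation}
Together with (i) for $\psi(p)=p$ and the two main theorems, this proves (ii). The statement on $|p|^\beta$ follows in the same way. The function $\sum_j2^{-j}\sin(2^jp_1)$ is H\"older continuous of every order $\beta<1$. By Parseval's identity and \eqref{eq:lines} it is not in $\cH$. This proves (iii).

For (iv), take $\theta\in C_c^\infty((1,4))$ with $\theta(2)=1$ and put
$$H(p)=\sum_{j\ge1}4^{-j}\theta(4^jp_2)\sin(4^jp_1).$$
This function is Lipschitz. If it belonged to $\cH_0$, then by \eqref{eq:lines} the norm of $\partial_1H$ in $L^2(0<p_1<2\pi)$ would depend continuously on $p_2$. But this norm equals $\sqrt\pi$ at $p_2=2\cdot4^{-j}$ and $0$ at $p_2=0$.
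\end{proof}

\begin{rem}
Lemma \ref{lem:product}\,(ii) with $K=G$ gives $\|G\|_{R/2}\le C(\Lambda|G|_R)^{1/2}$. Hence $\cH_0$ contains the interpolation space with parameters $(\frac12,1)$ mentioned in the introduction.
\end{rem}

\subsection{A Lipschitz Hamiltonian without a limit}

Let $m=1$ and $h_\eps(\xi)=\eps\sin(\xi/\eps)$. Although $h_\eps\to0$, the correction in \eqref{eq:ito} survives and acts as a viscosity. A similar effect is known for linear transport noise \cite{Gal}. We need only the following rough version. In it, $o(1)$ denotes a random variable that does not depend on $(t,x)$ and tends to zero in probability as first $|\Pi|\to0$ and then $\eps\to0$.

\begin{lemma}\label{lem:speed}
Fix $\lambda,\mu>0$, $\tau\in(0,T]$, $C_0\ge1$ and a nonempty closed convex set $D\subset\R^N$. Let $K=K_\eps$ be smooth with $|K|\le\lambda\eps$ and $\|\D^2K\|\le C_0\lambda/\eps$. Let $v$ solve
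$$\partial_tv=K(\nabla v)\,\dot W^\Pi,\qquad v(0,x)=v_0(x)=\sup_{p\in D}\Big(p\cdot x-\frac{|p|^2}{2\mu}\Big).$$
\begin{enumerate}
\item On $[0,\tau]\times\R^N$ we have $-o(1)\le v-v_0\le C_0\lambda^2\mu\tau+o(1)$.
\item If $N=1$, $D=\R$ and $K=\lambda h_\eps$, then $v(\tau)-v_0\ge\lambda^2\mu\tau/20-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n(t)$ be the number of $\gamma$-times in $(0,t]$. By the law of large numbers, $\gamma^2n(t)\to t$ in probability as $\gamma\to0$.

(i) Hopf's formula gives $v\ge v_0-\lambda\eps\sup|W|$. For the upper bound let $\gamma=\eps/(C_0\lambda\mu)$ and
$$A(t)=\lambda\eps\gamma\,n(t)-K\,W(\sigma_{n(t)}).$$
Then $A(0)=0$ and $A$ is nondecreasing in $t$. By the choice of $\gamma$, the function
$$v_0^*-KW(t)-A(t)=v_0^*-K\big(W(t)-W(\sigma_{n(t)})\big)-\lambda\eps\gamma\,n(t)$$
is convex. As for \eqref{eq:iter}, induction shows that it lies below $v(t)^*$ at each node $t$ of $\Pi$. Hence $v(t)\le v_0+\lambda\eps\gamma(n(t)+1)$ at the nodes. Between nodes $v$ is convex in $t$, and (i) follows.

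(ii) Let $\gamma=\pi^2\eps/(\lambda\mu)$. If $|s|=\gamma$, then $sK=\lambda\eps\gamma$ on a translate of $2\pi\eps\mathbb Z$. Restricting the supremum in Hopf's formula to these points gives
$$\cT_sv_0\ge v_0-\frac{\pi^2\eps^2}{2\mu}+\lambda\eps\gamma=v_0+\frac{\lambda^2\mu}{2\pi^2}\,\gamma^2 .$$
Apply Lemma \ref{lem:convex} with the partition of $[0,\tau]$ by the $\gamma$-times. The last, incomplete step costs at most $\lambda\eps\gamma$. Since $2\pi^2<20$, the claim follows.
\end{proof}

We now superpose two oscillations on each of a sequence of thin slabs in $p$-space. The coarser one raises a saddle-shaped solution and the finer one cancels this effect. A given partition may resolve the first without resolving the second.

\begin{proof}[Proof of Theorem \ref{thm:lip}]
All partitions in this proof are dyadic.

\emph{Step 1: Setting.} Choose smooth functions $\theta,\vartheta,\chi:\R\to[0,1]$ and $\zeta:\R\to[-1,1]$ as follows:
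\begin{itemize}
\item $\theta$ is supported in $[8,10]$ and $\theta(9)=1$;
\item $\vartheta$ is supported in $[4,14]$ and equals $1$ on $[5,13]$;
\item $\chi$ is supported in $[2,16]$ and equals $1$ on $[3,15]$;
\item $\zeta$ is supported in $[2,16]$, with $\zeta(6)=\zeta(12)=-1$ and $\zeta(7)=\zeta(11)=1$.
\end{itemize}
Fix $C_0\ge1$ such that the Hessian of $\theta(p_3/\delta)h_\eps(p_1)$ is bounded by $C_0/\eps$ whenever $\eps\le\delta$. Put $\lambda=(40C_0)^{1/2}$ and $\delta_j=20^{-j}$. For numbers $0<\eps_j'\le\eps_j\le\delta_j$ to be chosen, define
$$H^J(p)=\sum_{j=1}^J\Big(\theta(p_3/\delta_j)\,h_{\eps_j}(p_1)+\lambda\,\vartheta(p_3/\delta_j)\,h_{\eps_j'}(p_2)\Big),\qquad H=H^\infty .$$
The summands have disjoint supports. So these Hamiltonians are bounded and Lipschitz, uniformly in all the choices. Let
$$f(x)=\tfrac12(x_1^2-x_2^2+x_3^2),$$
and take $u_0\in C_c^\infty$ with $u_0=f-\frac14|x|^2$ on $B_1$. By \eqref{eq:lip} and \eqref{eq:modulus} there is $t_0=2^{-k}T\le1/(8C_0)$ such that, for each of these Hamiltonians and each partition,
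\begin{equation}\label{eq:bdry}
\Prob\big(|u^\Pi-u_0|\le\tfrac1{16}\text{ on }[0,t_0]\times\R^3\big)\ge0.9 .
\end{equation}

\emph{Step 2: Lower bound.} Let $w(t,x_1)$ be the solution with Hamiltonian $h_{\eps_j}$, path $W^\Pi$ and datum $\frac18x_1^2$. Put
$$\underline u=w(t,x_1)-x_2^2+9\delta_jx_3-162\,\delta_j^2-\lambda\eps_j'\int_0^t|\dot W^\Pi|\,\dif s .$$
Since $H(p_1,p_2,9\delta_j)=h_{\eps_j}(p_1)+\lambda h_{\eps_j'}(p_2)$, this is a subsolution for $H$. By Young's inequality, $\underline u(0)\le u_0-\frac18|x|^2$ on $B_1$. Lemma \ref{lem:speed}, with its parameters $(\lambda,\mu,\tau)$ equal to $(1,\frac14,t_0)$, gives
$$w-w(0)\le\tfrac1{32}+o(1)\ \text{ on }[0,t_0],\qquad w(t_0,0)\ge\frac{t_0}{80}-o(1).$$
If the first error is at most $\frac1{32}$ and the event in \eqref{eq:bdry} occurs, then $\underline u\le u^\Pi$ on $[0,t_0]\times\partial B_1$. By comparison the same holds in $[0,t_0]\times B_1$.

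Consequently, for all large $j$, the following is true. If $\eps_j$ is small, then $\Pi_j$ is fine enough, and then $\eps_j'$ is small enough, we have
\begin{equation}\label{eq:lower}
\Prob\big(u^{\Pi_j}(t_0,0)\ge t_0/100\big)\ge0.7 ,
\end{equation}
whatever the values of the other parameters.

\emph{Step 3: A supersolution on one slab.} Fix $j\le J$, write $y=x_3/\delta_j$, and consider the slab $1<y<17$. Choose $\eta_j\le t_0/1000$ with $\eta_j(\|\chi'\|_\infty+\|\zeta'\|_\infty)<\delta_j^2/2$. Let
$$e(x_2)=\tfrac12\dist(x_2,\pi\eps_j'\mathbb Z)^2,$$
and assume that $\eps_j'$ is so small that $e\le\eta_j/4$. Define
$$\psi=f+\chi(y)\,e(x_2)+\eta_j\,\zeta(y).$$
Then $|\partial_3\psi-x_3|<\delta_j/2$, and $\psi=f$ for $y\notin[2,16]$. So only the $j$-th summand of $H^J$ matters.

We claim that $\psi$ is a stationary supersolution where $y\notin[7.5,10.5]$. In this region the term with $\theta$ vanishes. The term with $\vartheta$ can be nonzero only for $y\in[3.5,14.5]$. Near such points $\psi$ depends on $x_2$ through
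$$e(x_2)-\tfrac12x_2^2=\min_{\xi\in\pi\eps_j'\mathbb Z}\big(\tfrac12\xi^2-\xi x_2\big).$$
Hence any smooth function touching $\psi$ from below has its $x_2$-derivative in $\pi\eps_j'\mathbb Z$, where $h_{\eps_j'}$ vanishes. This proves the claim.

For $5<y<13$ we use instead $\varphi=v(t,x_1,x_3)-\tilde w(t,x_2)$. Here $v$ and $\tilde w$ are the solutions of Lemma \ref{lem:speed} with $\mu=1$ and, respectively,
$$K=\theta(p_3/\delta_j)h_{\eps_j}(p_1),\quad D=\R\times[5\delta_j,13\delta_j],\qquad\text{and}\qquad K=\lambda h_{\eps_j'},\quad D=\R .$$
We have $\partial_3v\in[5\delta_j,13\delta_j]$, where the cutoff $\vartheta$ equals one, and $h_{\eps_j'}$ is odd. So the variables separate and $\varphi$ is a solution for $H^J$. Also $\varphi(0)=f$ for $5<y<13$.

Choose a dyadic fraction $\tau_j$ of $t_0$ with $(1+\lambda^2)C_0\tau_j\le\eta_j/8$, and restart $v$ and $\tilde w$ from their initial data at each multiple of $\tau_j$. By Lemma \ref{lem:speed}, on each of the finitely many resulting intervals $|\varphi-f|\le\eta_j/8+o(1)$. At the right endpoint of each interval,
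$$\varphi\le f+(C_0-\lambda^2/20)\tau_j+o(1)=f-C_0\tau_j+o(1).$$
Suppose that $\eps_j,\eps_j'$ are below a threshold depending only on $j$. Then for all sufficiently fine $\Pi$ the following holds with probability at least $1-2^{-j}/10$: we have $|\varphi-f|\le\eta_j/4$ up to time $t_0$, and every restart is an upward jump.

On this event $\psi<\varphi$ at $y=6$ and $y=12$, while $\psi>\varphi$ at $y=7$ and $y=11$. Therefore
$$\bar u=\begin{cases}\psi,&y\notin[6,12],\\ \min(\psi,\varphi),&y\in[6,7]\cup[11,12],\\ \varphi,&y\in[7,11],\end{cases}$$
is a supersolution on the slab between restarts, and it does not decrease at a restart. It equals $f$ near the boundary of the slab, and $\bar u\ge f-\eta_j$.

\emph{Step 4: Upper bound and choice of parameters.} Use Step 3 on the disjoint slabs $j=1,\dots,J$, and put $\bar u=f$ elsewhere. Outside these slabs $H^J(\nabla f)=0$. So for fine $\Pi$, with probability at least $0.9$, the function $\bar u+t_0/1000$ is a supersolution for $H^J$ that lies above $f$. Recall that $f\ge u_0$ on $B_1$ and $f=u_0+\frac14$ on $\partial B_1$. By \eqref{eq:bdry} and comparison in $B_1$, the solution for $H^J$ is at most $t_0/1000$ at $(t_0,0)$, with probability at least $0.8$. Fix such a partition $\Pi_J'$.

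The solutions for $H$ and $H^J$ differ by at most $\sup|H-H^J|\,\|\dot W^{\Pi_J'}\|_{L^1}$. Hence, if all $\eps_j$ with $j>J$ are small enough,
\begin{equation}\label{eq:upper}
\Prob\big(u^{\Pi_J'}(t_0,0)\le t_0/200\big)\ge0.7 .
\end{equation}

Choose the parameters in the order $\eps_1,\Pi_1,\eps_1',\Pi_1',\eps_2,\Pi_2,\dots$, with meshes tending to zero. Each choice is subject to finitely many smallness conditions, which involve only earlier choices. Then \eqref{eq:lower} and \eqref{eq:upper} hold for all large $j$ and $J$. A limit law of $u^\Pi(t_0,0)$ would give mass at least $0.7$ to each of two disjoint closed sets, which is impossible.
\end{proof}

\end{document}
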